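# A polynomial automorphism of affine 4-space with a transcendental dynamical degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit polynomial automorphism of $\mathbb A^4$, defined over $\mathbb Z$, whose second dynamical degree is transcendental over every field. In characteristic zero the dimension is optimal, since Dang and Favre proved that all dynamical degrees of automorphisms of $\mathbb A^3$ are algebraic. We also obtain a finite endomorphism of $\mathbb A^3$ with a transcendental dynamical degree.

## 1. Introduction

Let $f$ be a dominant rational self-map of $\mathbb P^d$, and let $h$ be the hyperplane class. The $k$-th degree of $f$ is $\deg_k f=(f^*h)^k\cdot h^{d-k}$, computed on the graph. The $k$-th dynamical degree is
$$\lambda_k(f)=\lim_{n\to\infty}\deg_k(f^n)^{1/n}.$$
The limit exists and does not depend on the birational model or the polarization [DS, Da, Tr].

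### Previous results

Dynamical degrees of monomial maps are algebraic, by Lin [Li] and Favre–Wulcan [FW]. Bell, Diller and Jonsson [BDJ] found a rational map of $\mathbb P^2$ with transcendental $\lambda_1$. With Krieger [BDJK] they found birational examples on $\mathbb P^d$ for $d\ge3$. Sugimoto [Su] found birational maps of $\mathbb P^d$, $d\ge6$, whose intermediate dynamical degrees are all transcendental. None of these constructions produces a polynomial automorphism. The homogeneous lift of the map in [BDJ] is a polynomial map of $\mathbb A^3$ with transcendental $\lambda_2$, but it is neither invertible nor finite.

For polynomial automorphisms, the known results all give algebraicity. In characteristic zero:

- The dynamical degrees of an automorphism of $\mathbb A^2$ are integers [FM]. Those of an endomorphism of $\mathbb A^2$ are algebraic integers of degree at most 2 [FJ].
- All dynamical degrees of an automorphism of $\mathbb A^3$ are algebraic, by Dang and Favre [DF].
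- In any dimension, $\lambda_1$ is algebraic if $\lambda_1^2>\lambda_2$. This is proved in [DF] for proper polynomial maps, and by Abboud and Xie [AX] for dominant endomorphisms of smooth affine varieties.
- For affine-triangular automorphisms of $\mathbb A^3$ and $\mathbb A^4$, $\lambda_1$ is an algebraic integer [BvS, SS].

Following a question of Blanc and van Santen, [DF, Conjecture 2] states that the dynamical degrees of a polynomial automorphism of $\mathbb A^d$ are weak Perron numbers of degree at most $d-1$. To our knowledge, it was open for every $d\ge4$ whether they are all algebraic.

### Results

Put
$$p(x,y,z)=(x^4+y^2+z^3)(x^2+y^2+z^3),\qquad q(x,y,z)=x^4+y^3+z^4.$$
Define $F(x_0,x_1,x_2,x_3)=(x_2,x_3,x_4,x_5)$ by
$$x_4=x_0+p(x_1,x_2,x_3),\qquad x_5=x_1+q(x_2,x_3,x_4).$$
This is a tame automorphism of $\mathbb A^4_{\mathbb Z}$. Throughout, $\theta=\log_23$ and $n_j=\lfloor j\theta\rfloor$.

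**Theorem.** There is a unique real number $\lambda>16$ with
$$\sum_{j\ge1}\bigl(4^j-2^{n_j+1}+(n_j-j)3^j\bigr)(4/\lambda)^j=1 .$$
This number, $\lambda\approx25.2$, is transcendental. Over every field the following hold.

1. $\lambda_1(F)=\lambda_3(F)=24$ and $\lambda_2(F)=\lambda$.
2. For every $d\ge4$, the automorphism $F\times\mathrm{id}$ of $\mathbb A^d$ has $\lambda_k=\lambda$ for all $2\le k\le d-2$.
3. The map $E(x_1,x_2,x_3)=(x_3,x_4,x_5)$, with $x_4=p(x_1,x_2,x_3)$ and $x_5=q(x_2,x_3,x_4)$, is a finite endomorphism of $\mathbb A^3$ with $\lambda_2(E)=\lambda$.

With [FM, FJ, DF], this determines the dimensions in which algebraicity holds.

**Corollary.** In characteristic zero, all dynamical degrees of all automorphisms of $\mathbb A^d$ are algebraic if and only if $d\le3$. The same statement for finite endomorphisms holds if and only if $d\le2$.

In particular, [DF, Conjecture 2] is false as a statement about all dynamical degrees. The original question in [BvS] concerns only $\lambda_1$, and we do not settle it.

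### Method

Lin's idea [Li] is to read degrees of any codimension from tropical data, as sums of lattice multiplicities over transversally meeting cones. We apply this idea to a correspondence that is only piecewise monomial at infinity, and carry out the count with valuations.

The orbits of $F$ satisfy $x_{j+2}-x_{j-2}=P_j(x_{j-1},x_j,x_{j+1})$, where $P_j$ is alternately $p$ and $q$. We show that deleting the left-hand sides does not change the intersection numbers that govern $\lambda_2$. This is an algebraic version of the anti-integrable limit of Aubry and Abramovici [AA].

The remaining equations define a correspondence of the plane with two tropical branches. At each step, one branch follows an irrational rotation and the other returns to an endpoint of an interval. This gives a renewal equation for $\lambda_2$. The strategy of combining an irrational rotation, a renewal equation and the Subspace Theorem comes from [BDJ].

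Degrees are unchanged by field extension, so we work over an algebraically closed field $\Bbbk$ of any characteristic.

## 2. The tropical dynamics

For $u,v>0$ put $|(u,v)|=\max(u,v)$ and
$$A(u,v)=\bigl(4u,\ 3\max(u,v)\bigr),\qquad B(u,v)=\bigl(2\max(u,v),\ 3v\bigr).$$
A word $W=W_n\cdots W_1\in\{A,B\}^n$ acts by composition. Set
$$M_n=\sum_{W\in\{A,B\}^n}|W(4,3)|.$$
The first values, from $n=0$, are $4,25,159,1007$.

Fix $n\ge1$ and put $m=2n+2$. In $\Bbbk[x_1,\dots,x_m]$ define
$$P_1=x_1^3+x_2^4,\qquad P_m=x_{m-1}^3+x_m^3,$$
and, for $1<j<m$,
$$P_j=\begin{cases}p(x_{j-1},x_j,x_{j+1})& j\text{ even},\\ q(x_{j-1},x_j,x_{j+1})& j\text{ odd}.\end{cases}$$
When $P_j$ is given by $p$, its *factors* are the two trinomials displayed in the definition of $p$. Otherwise its only factor is $P_j$ itself. We will use the following property.

> $(*)$ Each factor of $P_j$ is a sum of one power of each variable $x_i$ with $|i-j|\le1$ and $1\le i\le m$. All exponents lie in $\{2,3,4\}$. For each such variable, its exponents in the factors of $P_j$ add up to at least 3.

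Choose a factor $Q_j$ of $P_j$ for each $j<m$. We encode this choice by the word $W$ in which $W_k=A$ if $Q_{2k}$ is given by $x^4+y^2+z^3$, and $W_k=B$ otherwise.

Given $w_1,\dots,w_m\in\mathbb R\cup\{-\infty\}$, assign weight $ew_i$ to $x_i^e$. Call a factor *tied* if the largest weight of its terms is attained at least twice.

**Lemma 1.** If $w_2>0$ and $Q_1,\dots,Q_{m-1}$ are tied, then
$$(w_{m-1},w_m)=3^{-n-1}w_2\cdot W(4,3),$$
and $P_m$ is not tied.

*Proof.* Let $\mathcal C$ be the set of positive pairs $(u,v)$ for which $u/v$ is a rational number in $[2/3,4/3]$ with negative 3-adic valuation. Note that $u\ne v$ on $\mathcal C$. On the ratio $r=u/v$, the maps $A$ and $B$ act by
$$r\mapsto\tfrac43\min(r,1),\qquad r\mapsto\tfrac23\max(r,1).$$
Hence both preserve $\mathcal C$.

Since $Q_1$ is tied, $(w_1,w_2)=\frac{w_2}{3}(4,3)\in\mathcal C$. Suppose that $(w_{2k-1},w_{2k})=(u,v)\in\mathcal C$ with $k\le n$. If the first two terms of a tied trinomial have different weights, then the weight of the third is the larger of the two. We apply this twice in each case.

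- Let $W_k=A$. Since $4u>2v$, the tie in $Q_{2k}$ gives $3w_{2k+1}=4u$. The first two terms of $Q_{2k+1}$ have weights $4v\ne4u$, so $w_{2k+2}=\max(u,v)$.
- Let $W_k=B$. Since $2u\ne2v$, we get $3w_{2k+1}=2\max(u,v)$. This is less than $4v$, so $w_{2k+2}=v$.

In both cases $(w_{2k+1},w_{2k+2})=\frac13W_k(u,v)\in\mathcal C$. The formula follows by induction. Finally $w_{m-1}\ne w_m$, so $P_m$ is not tied. ∎

## 3. An exact count

Let $\mathcal L$ be the affine space of tuples $L=(L_1,\dots,L_m)$, where $L_j$ is a polynomial of degree at most 1 in the variables $x_i$ with $|i-j|\le2$ and $1\le i\le m$.

**Proposition 2.** For every $L\in\mathcal L$,
$$\dim_\Bbbk\ \Bbbk[x_1,\dots,x_m]/(P_1-L_1,\dots,P_m-L_m)=3\cdot4^nM_n .$$

*Proof.* Let $\mathcal X\subset\mathcal L\times\mathbb A^m$ be the subscheme defined by the equations $P_j=L_j$. We first prove that $\mathcal X\to\mathcal L$ is proper, using the valuative criterion.

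Let $\mathcal O\supset\Bbbk$ be a discrete valuation ring with fraction field $K$, and write $w=-\operatorname{ord}$. Suppose that $L$ has coefficients in $\mathcal O$ and that $x\in K^m$ solves the equations. Put $w_i=w(x_i)$, and $w_i=-\infty$ for $i\notin[1,m]$. We must show that all $w_i\le0$. Assume that some $w_i>0$. We have
$$w(P_j)=w(L_j)\le\max(0,w_{j-2},\dots,w_{j+2}).\tag{1}$$

*Step 1: there are no peaks.* Call $i\in[2,m]$ a *right peak* if $w_i>0$ and
$$w_i\ge3\max(w_{i-1},w_{i-2},w_{i-3}).$$
Define *left peaks* $i\in[1,m-1]$ in the same way, using $w_{i+1},w_{i+2},w_{i+3}$.

Suppose that $i$ is a right peak. By $(*)$, in each factor of $P_{i-1}$ the power of $x_i$ has weight at least $2w_i$. The other terms have weight at most $\frac43w_i$. So the power of $x_i$ dominates each factor, and $w(P_{i-1})\ge3w_i$. By (1), this forces $w_{i+1}\ge3w_i$. Thus $i+1\le m$, and $i+1$ is again a right peak.

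This cannot continue indefinitely, so there are no right peaks. The argument uses only $(*)$ and (1), which are symmetric under reversing the indices. So there are no left peaks either.

*Step 2: every $P_j$ has a tied factor.* Put $\mu_j=\max(w_{j-1},w_j,w_{j+1})$ for $1\le j\le m$.

Suppose that $\mu_j\le0$. Choose $i$ with $w_i>0$ and $|i-j|$ minimal, so that $|i-j|\ge2$. If $i>j$, then $i-1,i-2,i-3$ are all closer to $j$ than $i$ is, so $i$ is a right peak. If $i<j$, it is a left peak. Both are impossible, so $\mu_j>0$.

Next, $w_{j\pm2}<3\mu_j$, since otherwise $j\pm2$ would be a peak. By (1), $w(P_j)<3\mu_j$. If no factor of $P_j$ were tied, the value of $w$ on each factor would be the largest weight of its terms. Then $(*)$ would give $w(P_j)\ge3\mu_j$, a contradiction.

*Step 3: the family is finite and flat.* Since $P_1$ is tied and $\mu_1>0$, we have $w_2>0$. Choose a tied factor $Q_j$ for each $j<m$. Lemma 1 says that $P_m$ is not tied, contradicting Step 2. This proves properness.

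The morphism $\mathcal X\to\mathcal L$ is also affine, hence finite. Since $\mathcal X$ is defined by $m$ equations, it is a complete intersection of pure dimension $\dim\mathcal L$. It is therefore Cohen–Macaulay, and so it is flat over the smooth variety $\mathcal L$. All fibres thus have the same length, and we may take $L=0$.

*Step 4: the fibre over $0$.* The length of a zero-dimensional complete intersection is additive when one of its equations is factored. The required length is therefore $\sum_WN_W$, where
$$N_W=\dim_\Bbbk\mathcal R_W/(P_m),\qquad \mathcal R_W=\Bbbk[x_1,\dots,x_m]/(Q_1,\dots,Q_{m-1}).$$
Each $Q_j$ is monic in its last variable $x_{j+1}$, of degree 4 for odd $j$ and degree 3 for even $j$. So $\mathcal R_W$ is a free $\Bbbk[x_1]$-module of rank $4\cdot12^n$. The number $N_W$ is the degree in $x_1$ of the determinant of multiplication by $P_m$.

This determinant is the product of the values of $P_m$ at the $4\cdot12^n$ solutions of $Q_1=\dots=Q_{m-1}=0$ over $\overline{\Bbbk(x_1)}$, counted with multiplicity. Extend the valuation at infinity to this field, and let $w$ be its negative, so that $w$ extends $\deg_{x_1}$.

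At each solution all the $Q_j$ are tied, $w_1=1$ and $w_2=3/4$. Lemma 1 gives
$$w(P_m)=3\max(w_{m-1},w_m)=\tfrac34\cdot3^{-n}|W(4,3)|.$$
Hence $N_W=3\cdot4^n|W(4,3)|$. Summing over $W$ proves the proposition. ∎

## 4. Degrees of the iterates

For a dominant polynomial map $f$ of $\mathbb A^d$, the number $\deg_2f$ is the length of $\Pi\cap f^{-1}(\Pi')$. Here $\Pi$ is a general affine plane and $\Pi'$ is a general affine subspace of codimension 2. Indeed, the boundary of the graph in $\mathbb P^d\times\mathbb P^d$ has dimension $d-1$, so $d$ general hyperplane conditions avoid it.

We also need a standard comparison.

**Lemma 3.** Fix rational self-maps $\varphi,\psi$ of $\mathbb P^d$, with $\varphi$ birational and $\psi$ dominant. Then $\deg_k(\psi f\varphi)/\deg_kf$ is bounded above and below by positive constants independent of the dominant map $f$.

*Proof.* On a normal model resolving the maps involved,
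$$\deg_k(\psi f\varphi)=(f^*\psi^*h)^k\cdot((\varphi^{-1})^*h)^{d-k}.$$
On a fixed model, $h$ and $\psi^*h$ are nef and big. So for some $c>0$, both $ch-\psi^*h$ and $c\psi^*h-h$ are classes of effective $\mathbb Q$-divisors. The same holds with $\varphi^{-1}$ in place of $\psi$. Dominant pullback preserves effectivity, and an effective divisor has nonnegative intersection with a product of nef classes. Now replace the $d$ factors one at a time. ∎

**Proposition 4.** Both $\deg_2(F^n)$ and $\deg_2(E^n)$ lie between two positive constant multiples of $4^nM_n$.

*Proof.* With $m=2n+2$, we have $F^n(x_0,\dots,x_3)=(x_{m-2},\dots,x_{m+1})$, where
$$P_j=x_{j+2}-x_{j-2}\qquad(2\le j\le m-1).\tag{2}$$
Take the automorphisms
$$\varphi(y)=(y_0,y_1,y_2,\ y_3+y_1^3+y_2^4),\qquad \psi(y)=(y_0-y_1^3-y_2^3,\ y_1,y_2,y_3).$$
A general plane in $\mathbb A^4$ is a graph over the two middle coordinates. So $\deg_2(\psi F^n\varphi)$ is the length of the scheme defined by (2) and
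$$x_0=\ell_1(x_1,x_2),\qquad x_3-P_1=\ell_2(x_1,x_2),$$
$$x_{m-2}-P_m=\ell_3(x_{m-1},x_m),\qquad x_{m+1}=\ell_4(x_{m-1},x_m),$$
for general affine-linear functions $\ell_i$. Eliminating $x_0$ and $x_{m+1}$ gives a system $P_j=L_j$ with $L\in\mathcal L$. By Proposition 2,
$$\deg_2(\psi F^n\varphi)=3\cdot4^nM_n.$$

Similarly, $E^n(x_1,x_2,x_3)=(x_{m-1},x_m,x_{m+1})$, where $P_j=x_{j+2}$ for $2\le j\le m-1$. This time take
$$\varphi(y)=(y_1,y_2,\ y_3+y_1^3+y_2^4),\qquad\psi(y)=(y_1^3+y_2^3,\ y_2,y_3).$$
A general plane in the source and a general line in the target impose
$$x_3-P_1=\ell_1(x_1,x_2),\qquad P_m=\ell_2(x_m),\qquad x_{m+1}=\ell_3(x_m).$$
Proposition 2 again gives $\deg_2(\psi E^n\varphi)=3\cdot4^nM_n$. Lemma 3 completes both cases. ∎

## 5. The renewal equation

Define
$$G(t)=\sum_{j\ge1}n_j(3t)^j,\qquad H(t)=\sum_{j\ge1}2^{n_j+1}t^j,$$
which converge for $|t|<1/3$, and put
$$R(t)=\frac{4t}{1-4t}-\frac{3t}{(1-3t)^2}+G(t)-H(t).\tag{3}$$
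The equation in the Theorem is $R(4/\lambda)=1$.

**Proposition 5.** We have
$$1+\sum_{n\ge0}M_nt^{n+1}=\frac1{(1-4t)(1-R(t))}.$$
The equation $R(t)=1$ has a unique solution $t_0\in(0,1/4)$. It satisfies $t_0<1/6$, and it is the radius of convergence of $\sum M_nt^n$.

*Proof.* For a positive vector $c$, define the formal series
$$\Phi(c)=\sum_{n\ge0}t^n\sum_{W\in\{A,B\}^n}|Wc|.$$
It is homogeneous of degree 1 in $c$, and
$$\Phi(c)=|c|+t\Phi(Ac)+t\Phi(Bc).\tag{4}$$

Put $e_+=(4,3)$ and $e_-=(2,3)$. For $j\ge2$ put $c_j=(u_j,3^j)$, where $u_j=2^{n_{j-1}+2}$ is the unique power of 2 strictly between $2\cdot3^{j-1}$ and $4\cdot3^{j-1}$. Thus $c_2=(8,9)$. Directly from the definitions,
$$Ae_+=4e_+,\qquad Be_-=3e_-,\qquad Be_+=Ae_-=c_2 .$$
With $Z=1+t^2\Phi(c_2)$, equation (4) gives
$$1+t\Phi(e_+)=\frac Z{1-4t},\qquad1+t\Phi(e_-)=\frac Z{1-3t}.\tag{5}$$

For $j\ge2$ there are two cases.

- $(+)$ If $u_j>3^j$, then $Ac_j=|c_j|e_+$ and $Bc_j=c_{j+1}$, with $u_{j+1}=2u_j$.
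- $(-)$ If $u_j<3^j$, then $Bc_j=|c_j|e_-$ and $Ac_j=c_{j+1}$, with $u_{j+1}=4u_j$.

In case $(\pm)$, equation (4) reads
$$\Phi(c_j)-t\Phi(c_{j+1})=|c_j|\bigl(1+t\Phi(e_\pm)\bigr).$$
Let $S_\pm$ be the sum of $|c_j|t^j$ over the indices $j\ge2$ in case $(\pm)$. Multiplying by $t^j$, summing, and using (5), we get
$$Z-1=Z\left(\frac{S_+}{1-4t}+\frac{S_-}{1-3t}\right).\tag{6}$$

Since $u_{j+1}/u_j=2^{n_j-n_{j-1}}$, the difference $n_j-n_{j-1}$ is 1 in case $(+)$ and 2 in case $(-)$. Therefore
$$S_+=\sum_{j\ge2}\left(2u_j-\tfrac12u_{j+1}\right)t^j=4t-(1-4t)H(t),$$
$$S_-=\sum_{j\ge2}(n_j-n_{j-1}-1)(3t)^j=(1-3t)G(t)-\frac{3t}{1-3t}.$$
So the expression in parentheses in (6) is $R(t)$, and $Z=1/(1-R)$. Since $\Phi(e_+)=\sum M_nt^n$, the stated identity follows from (5).

The expression for $R$ in (6) shows that it has nonnegative coefficients and increases from $0$ to $\infty$ on $[0,1/4)$. So $t_0$ exists and is unique. Since $S_+=32t^3+\cdots$ and $S_-=9t^2+81t^4+\cdots$, we have
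$$R(1/6)\ge\tfrac49+\tfrac58>1.$$
Finally, $|R(t)|<1$ for $|t|<t_0$. The generating function is therefore holomorphic on that disc, and it has a pole at $t_0$. ∎

## 6. Transcendence

The series $G$ and $H$ are of Hecke–Mahler type. For the transcendence of individual values of such series, see [BL, LOW] and the references there. We need a combination of two values, so we give a proof. It follows the Subspace Theorem approach of [BDJ, LOW].

**Proposition 6.** If $t\in(0,1/3)$ is algebraic, then $G(t)-H(t)$ is transcendental.

We use two classical theorems. Write $\{x\}$ for the fractional part of $x$ and $\|x\|$ for its distance to $\mathbb Z$.

**Baker's bound** ([Ba, Theorem 3.1], applied to $\log2$ and $\log3$). There are $c_0\in(0,1)$ and $\kappa>0$ such that
$$\|k\theta\|\ge c_0k^{-\kappa}\qquad(k\ge1).\tag{7}$$

**Evertse's inequality** ([Ev, Theorem 2]; see also [EG, Chapter 6]). Let $K\subset\mathbb R$ be a number field. Normalize its absolute values so that the product formula holds and the given real place has the usual absolute value. Let $S$ be a finite set of places containing the archimedean ones, and put
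$$\mathcal H(\xi_0,\dots,\xi_N)=\prod_{v\in S}\max(1,|\xi_0|_v,\dots,|\xi_N|_v).$$
For every $N\ge0$ and $\varepsilon>0$ there is $c>0$ with the following property. If $\xi_0,\dots,\xi_N$ are $S$-integers with no vanishing nonempty subsum, then
$$|\xi_0+\dots+\xi_N|\prod_{k=0}^N\prod_{v\in S}|\xi_k|_v\ \ge\ c\,\max_k|\xi_k|\cdot\mathcal H(\xi_0,\dots,\xi_N)^{-\varepsilon}.$$
(For $N=0$ this follows from the product formula.) In particular, if $\xi_1,\dots,\xi_N$ are $S$-units, then
$$|\xi_0+\dots+\xi_N|\ \ge\ c\,\mathcal H(\xi_0)^{-1}\,\mathcal H(\xi_0,\dots,\xi_N)^{-\varepsilon}.\tag{8}$$

*Proof of Proposition 6.* Suppose that $\Omega=G(t)-H(t)$ is algebraic. Put $y=3t\in(0,1)$ and $K=\mathbb Q(t,\Omega)$. Choose $S$ so that $2,3,t,1-y$ are $S$-units and $\Omega$ is an $S$-integer.

Let $a/b$ run through the continued fraction convergents of $\theta$ that are smaller than $\theta$, with $b$ large. Put $\delta=b\theta-a$. Then
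$$0<\delta<1/b,\qquad\|k\theta\|\ge\delta\quad(1\le k\le b).\tag{9}$$

*Step 1: an $S$-integer with a sparse expansion.* Let
$$I=\{i>b:\ \{i\theta\}<\delta\}.$$
This set is infinite because $\theta$ is irrational. For $i>b$, the difference $n_i-n_{i-b}$ is $a+1$ if $i\in I$, and $a$ otherwise. With $X=2^at^b$ and $Y=3^bt^b$, it follows that
$$(1-Y)G(t)=G_b+\sum_{i\in I}3^it^i,\qquad(1-X)H(t)=H_b+\sum_{i\in I}2^{n_i}t^i,$$
where
$$G_b=\sum_{j=1}^bn_jy^j+\frac{ay^{b+1}}{1-y},\qquad H_b=\sum_{j=1}^b2^{n_j+1}t^j.$$
Define
$$\xi=(1-X)(1-Y)\Omega-(1-X)G_b+(1-Y)H_b.$$
This is a polynomial in $t,\Omega,(1-y)^{-1}$ of degree $O(b)$, with integer coefficients of size $e^{O(b)}$. So $\xi$ is an $S$-integer, and
$$\mathcal H(\xi)\le e^{c_1b}\tag{10}$$
with $c_1$ independent of $b$. The preceding identities give
$$\xi=\sum_{i\in I}\Bigl[\bigl(3^it^i-2^{n_i}t^i\bigr)+\bigl(3^b2^{n_i}t^{i+b}-2^a3^it^{i+b}\bigr)\Bigr].\tag{11}$$
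Each $i\in I$ contributes four signed *terms*, all of them $S$-units. Call the exponent of $t$ in a term its *level*.

*Step 2: the levels are far apart.* For $i\in I$ we have $\{i\theta\}\in(0,\delta)$ and $\{(i+b)\theta\}\in(\delta,2\delta)$. So $I$ and $I+b$ are disjoint, and each level carries exactly two terms.

If two distinct levels differ by $k$, then $\|k\theta\|<2/b$. By (7), distinct levels therefore differ by at least
$$g_b=(c_0b/2)^{1/\kappa}.$$
By (9), distinct elements of $I$ differ by more than $b$. Hence, for every positive integer $C$, at most $4C$ terms have level at most $Cb$.

*Step 3: there is little cancellation within a level.* We have $2^{n_i}=3^i2^{-\{i\theta\}}$ and $2^a=3^b2^{-\delta}$. So the two terms of level $l$ are $2^{-s}y^l$ and $-2^{-s'}y^l$, where
$$(s,s')=(0,\{i\theta\})\ \text{ if }l=i,\qquad(s,s')=(\{i\theta\},\delta)\ \text{ if }l=i+b.$$
In both cases $0\le s<s'<1$. The difference $s'-s$ equals $\|i\theta\|$ or $\|(i-b)\theta\|$, so it is at least $c_0l^{-\kappa}$ by (7). Also $2^{-s}-2^{-s'}\ge(s'-s)/3$.

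Thus the sum of the two terms of level $l$ is positive and at most $y^l$. Each of the two terms, and also their sum, has absolute value at least
$$\tfrac13c_0l^{-\kappa}y^l.\tag{12}$$

*Step 4: no subsum vanishes.* Fix a positive integer $C$ with $y^C<e^{-c_1-1}$. Let $\tau_1,\dots,\tau_N$ be the terms of level at most $Cb$, so that $0\le N\le4C$. Put
$$T=\xi-\tau_1-\dots-\tau_N.$$
By (11), $T$ is the sum of all the remaining terms. By Step 3,
$$0<T\le\frac{y^{Cb}}{1-y}.\tag{13}$$

We claim that, for large $b$, no nonempty subsum of $\xi,-\tau_1,\dots,-\tau_N$ vanishes. The full sum is $T>0$. Every other nonempty subsum has the form
$$-\sum_{k\in J}\tau_k\qquad\text{or}\qquad T+\sum_{k\in J}\tau_k,$$
with $J\ne\emptyset$. Let $l\le Cb$ be the lowest level occurring in $J$. By (12), its contribution has absolute value at least $\frac13c_0(Cb)^{-\kappa}y^l$. By Step 2, all higher levels together, including those in $T$, contribute at most $2y^{l+g_b}/(1-y)$ in absolute value. Since $y^{g_b}$ decays faster than any power of $b$, the lowest level dominates for large $b$. This proves the claim.

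*Step 5: conclusion.* Each $\tau_k$ is, up to sign, a product of powers of $2$, $3$ and $t$ with exponents $O(Cb)$. Hence
$$\mathcal H(\xi,-\tau_1,\dots,-\tau_N)\le e^{c_2b},$$
where $c_2>0$ may depend on $C$ but not on $b$. Apply (8) with $\varepsilon=1/c_2$, and use (10). Since $N$ takes only finitely many values, we obtain
$$T\ge c\,e^{-(c_1+1)b}$$
with $c>0$ independent of $b$. By the choice of $C$, this contradicts (13) for large $b$. ∎

## 7. Proof of the Theorem

By Proposition 5, $\lambda=4/t_0$ is the unique solution greater than 16 of the stated equation, and $\lambda>24$. If $t_0$ were algebraic, then $R(t_0)=1$ and (3) would make $G(t_0)-H(t_0)$ algebraic. This contradicts Proposition 6, so $\lambda$ is transcendental.

Propositions 4 and 5 give
$$\lambda_2(F)=\lambda_2(E)=4\limsup_nM_n^{1/n}=\lambda.$$
The map $E$ is finite because $p$ and $q$ are monic in their first variable. This proves part 3.

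For the other degrees of $F$, extend the recurrence defining $F$ to all $j\in\mathbb Z$, and regard each $x_j$ as a polynomial in $x_0,\dots,x_3$. We have $\deg x_4=7$. From then on, as in Step 1 of Proposition 2, the power of the newest variable dominates each factor. The degree is thus multiplied alternately by 4 and 6, and $\deg_1(F^n)=28\cdot24^{n-1}$.

Going backwards, $\deg x_{-1}=4$, and the degree is then multiplied alternately by 6 and 4. So $\deg_3(F^n)=\deg_1(F^{-n})=24^n$. This proves part 1.

For part 2, compute on $\mathbb P^4\times\mathbb P^{d-4}$ with the sum of the two hyperplane classes. The $k$-th degree of $F^n\times\mathrm{id}$ is
$$\sum_{j=0}^4\binom kj\binom{d-k}{4-j}\deg_j(F^n).$$
For $2\le k\le d-2$, the term $j=2$ has a positive coefficient. It has the largest growth rate because $\lambda>24$. Hence $\lambda_k(F\times\mathrm{id})=\lambda$. ∎
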